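\documentclass{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sign}{{\rm sign}\,}

\begin{document}

\title{Diluted Spin Glasses in a Field Beyond Criticality:\\ a Fifth-Order Transition at Zero Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the ground-state energy of an Ising spin glass on a Bethe lattice departs from its replica-symmetric value at the end of the de Almeida-Thouless line. Let $1+\tau$ be the leading eigenvalue of the integral equation that locates the line. For $\pm1$ couplings, any connectivity $c\ge3$ and a Gaussian field of any mean and non-zero variance, we prove that the excess energy lies between constant multiples of $\tau^5$ and $\tau^5\ln^6(1/\tau)$. At positive temperature we prove that the excess free energy is at least of order $\tau^3$, with an amplitude given by the eigenvector integrals of the six-point susceptibilities. The zero-temperature transition thus has a different exponent from the rest of the line. The lower bounds follow from interpolation and the upper bound from a local algorithm. No cavity assumption is used.
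\end{abstract}

\maketitle

\section{Introduction}

A mean-field spin glass in a field loses replica symmetry (RS) on the de Almeida-Thouless (dAT) line \cite{dAT}. Close to the line it is described by a cubic Landau theory, whose couplings are two six-point susceptibilities $\omega_1$ and $\omega_2$. Their ratio $\lambda=\omega_2/\omega_1$ fixes the breaking point and the dynamical exponents \cite{GKS,PR}. On the Bethe lattice \cite{MP} the line was first located by following two copies of the cavity fields \cite{PPR}. Parisi, Ricci-Tersenghi and Rizzo \cite{PRR} then used cavity arguments to express $\omega_1$ and $\omega_2$ through the critical eigenvector of a linear integral equation. They followed the line down to zero temperature, where it ends at a finite field and $\lambda$ tends to $1/2$.

The regular limit of $\lambda$ suggests that the cubic theory extends to the end point, but later work has shown that this point is special. The loop expansion around it gives upper critical dimension eight instead of six. Its critical objects are clusters of spins with vanishing excitation energy, and a chain of length $L$ carries an effective coupling of order $1/L$ \cite{Ang22,Ang25}. In the glassy phase the extreme values of the cavity fields obey closed equations \cite{Perr}. These studies are based on the cavity method, and to our knowledge the singularity of the energy itself has not been determined. On the rigorous side, the dAT line is exact in the Sherrington-Kirkpatrick model \cite{Ton,Lop}. For diluted models there are interpolation bounds \cite{FLT,PT,LO} and, since recently, proofs of the M\'ezard-Parisi variational formula for a large class of them \cite{Pan,OAI}. The formula does not by itself give critical exponents.

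In this paper we study the actual free energy on the random graph. We first show that the integrals of Ref.~\cite{PRR} are the coefficients of a rigorous cubic bound, in which $\lambda$ is the optimal Parisi parameter. The amplitude of this bound vanishes with the temperature. Our main result identifies what replaces it: {\it at zero temperature the exponent of the energy singularity is five}.

The paper is organized as follows. Section \ref{outline} defines the model and states the results. In section \ref{lower} we prove the lower bounds. In section \ref{two} we estimate the difference between two solutions of the cavity equations on the tree, and in section \ref{upper} we use this estimate to construct configurations of low energy. Section \ref{concl} contains the conclusions. The appendix shows that the critical point exists for every connectivity.

\section{Outline of the Results}
\label{outline}

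We consider $N$ Ising spins on a uniformly random regular graph of connectivity $c=M+1\geq3$, with
\beq
{\cal H}=-\sum_{(ij)}J_{ij}s_is_j-\sum_iH_is_i\ .
\eeq
The couplings are independent and equal to $\pm1$ with equal probability. The fields are independent Gaussians of mean $H$ and standard deviation $\Delta>0$. This is the model of Ref.~\cite{PRR} with an arbitrarily small dispersion of the field, which removes the degeneracy of the ground state. A random gauge transformation allows us to replace the density of the fields by its even part, and we do so throughout. We write $F_N$ and $E_N$ for the mean free energy and the mean ground-state energy per spin.

Let $P$ be {\it any} solution of the RS equation
\beq
u\stackrel{d}{=}\tilde u(J,h)\,,\qquad h=H_0+u_1+\dots+u_M\,,\qquad
\tilde u(J,h)=\beta^{-1}{\rm arctanh}(\tanh\beta J\tanh\beta h)\,,
\label{RS}
\eeq
where $u$ and the independent $u_i$ have law $P$. At $T=0$ one has $\tilde u=J[h]$, where $[h]$ is $h$ clipped to $[-1,1]$. We call $\rho_k$ the density of $H_0+u_1+\dots+u_k$, and $F_{RS}$, $E_{RS}$ the Bethe free energy and ground-state energy of $P$. The distance $\tau$ from the dAT line is defined by the leading eigenvalue of the equation of Ref.~\cite{PRR},
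\beq
(1+\tau)\,g(u)=M\int dh\,(\rho_{M-1}*g)(h)\;\EE_J\Big[\delta\big(u-\tilde u(J,h)\big)\,\big(\partial_h\tilde u(J,h)\big)^2\Big]\,,\qquad g\ge0\,,
\label{eig}
\eeq
so that $\tau>0$ on the glassy side. At $T=0$ this becomes
\beq
(1+\tau)\,g(u)=M\int_{-1}^1\rho_{M-1}(u-t)\,g(t)\,dt\,,\qquad |u|\le1\,,
\label{eig0}
\eeq
and we normalize $\int_{-1}^1g^2=1$.

The symbols $C$ and $\kappa$ denote positive constants that may change from line to line. They depend only on $M$, on a compact set containing $(H,\Delta)$ on which $\Delta>0$, and on $T$ when $T>0$. The densities $\rho_k$ have bounded derivatives and are at least $\kappa$ on any fixed bounded interval. By eq.~(\ref{eig0}), at $T=0$ the eigenvector is even and Lipschitz on $[-1,1]$, with $\kappa\le g\le C$.

\medskip
{\it Positive temperature.} Let $\langle\langle\cdots\rangle\rangle_k$ be the integral over $h$ with weight $g^{*k}*\rho_{c-k}$, let $m=\tanh\beta h$, and set
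\beq
W_0=\langle\langle(1-m^2)^2\rangle\rangle_2\,,\qquad
W_1=\langle\langle(1-m^2)^3\rangle\rangle_3\,,\qquad
W_2=\langle\langle2m^2(1-m^2)^2\rangle\rangle_3\,.
\eeq
The main formula of Ref.~\cite{PRR} is $\lambda=W_2/W_1$. We will prove that $\liminf F_N-F_{RS}\ge\kappa\tau^3$ for all small $\tau>0$. If $W_2/W_1$ stays below one by a fixed margin, then more precisely
\beq
\liminf_{N\to\infty}F_N-F_{RS}\ \ge\ A\,\tau^3-C\tau^{7/2}\,,\qquad
A=\frac{M(M+1)}{48(M-1)^2}\;\frac{T\,W_0^3}{W_2(W_1-W_2)}\,.
\label{resT}
\eeq

{\it Zero temperature.} Let $\Omega=(g*g*g*\rho_{M-2})(0)$. We will prove that there is an absolute constant $\kappa_0>0$ such that, for $0<\tau\le\kappa$,
\beq
\boxed{\ \frac{\kappa_0\,(M+1)\;\tau^5}{[M(M-1)\,\Omega\,g(1)^2]^2}\ \le\ \liminf_{N\to\infty}E_N-E_{RS}\ \le\ \limsup_{N\to\infty}E_N-E_{RS}\ \le\ C\,\tau^5\ln^6\frac1\tau\ }
\label{res0}
\eeq
For $\tau\le0$ the same arguments give $E_N\to E_{RS}$. Thus the excess energy is $\tau^{5+o(1)}$, and this is the sense in which the transition is of fifth order.

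The following two remarks are meant only as motivation. If $P$ and $g$ tend to their zero-temperature forms along the line, then $W_0\simeq4T/(3M)$ and $W_1\simeq2W_2\simeq16\,T\Omega/15$, so that
\beq
A\simeq\frac{25}{144}\,\frac{(M+1)\,T^2}{[M(M-1)\,\Omega]^2}\,.
\eeq
The cubic term therefore disappears although $\lambda\to1/2$. The left side of (\ref{res0}) has the form $A\tau^3$, with $T$ replaced by a multiple of $\tau/g(1)^2$.

The exponent also has a geometrical meaning. Spins with a local field smaller than $\tau$ have density $\tau$, and each of their branches percolates with probability of order $\tau$. The branching points of the resulting network have density $\tau^4$. They are joined by chains of length $1/\tau$, which carry couplings of order $\tau$. The frustration of this network costs an energy $\tau^4\cdot\tau$.

\section{The lower bounds}
\label{lower}

\subsection{Expansion of the variational bound}

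We perturb the RS point inside the one-step replica-symmetry-breaking bound, as Toninelli did in the fully connected case \cite{Ton}. The site and edge terms are
\beq
\varphi_s=\frac1\beta\ln\sum_{s_0,\dots,s_c}e^{\beta[H_0s_0+\sum_{j=1}^c(J_js_0+h_j)s_j]}\,,\qquad
\varphi_e=\frac1\beta\ln\sum_{s_1,s_2}e^{\beta[Js_1s_2+h_1s_1+h_2s_2]}\,.
\eeq
A {\it survey} $\zeta$ is a probability distribution of a cavity field. Given a law $\pi$ on surveys, we define
\beq
\Phi(\pi)=\Phi_s-\frac c2\,\Phi_e\,,\qquad
\Phi_{s,e}=\frac1y\,\EE\ln\int e^{y\varphi_{s,e}}\prod_jd\zeta_j(h_j)\,,
\eeq
where $\EE$ averages over the disorder and over independent surveys $\zeta_j$ of law $\pi$. Theorem 2 of Ref.~\cite{LO} states that, for symmetric couplings, every $\pi$ and every $x=y/\beta\in(0,1)$,
\beq
\liminf_{N\to\infty}F_N\ge-\Phi(\pi)\,.
\label{interp}
\eeq
The theorem is formulated for bounded fields and the configuration model, with each input divided by $2\cosh\beta h_j$. This factor can be absorbed into the surveys, and the resulting constants cancel between the two terms. Gaussian fields follow by truncation. Simple graphs follow because the free energy concentrates and simplicity has a probability bounded away from zero. Since $E_N\ge F_N$, the limit $\beta\to\infty$ at fixed $y$ gives the same bound on $E_N$, with $\varphi_{s,e}$ replaced by the corresponding maxima.

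Let $\pi_0$ be the law of a point mass at a field of density $\rho_M$. By definition $-\Phi(\pi_0)$ is $F_{RS}$, or $E_{RS}$ at $T=0$. Both $\Phi_s$ and $\Phi_e$ are multilinear in the laws of their inputs. For a signed measure $\nu$ of zero mass, let $\Phi^{(k)}_{s,e}$ be their values with $k$ inputs of law $\nu$ and the others of law $\pi_0$. By eq.~(\ref{RS}), summing over $M$ of the outer spins of the site term turns it into the edge term, plus a constant independent of the remaining input. Hence $\Phi_s^{(1)}=\Phi_e^{(1)}$, the linear term cancels, and
\beq
\Phi(\pi_0+\epsilon\nu)-\Phi(\pi_0)=\epsilon^2B(\nu,\nu)+\sum_{k=3}^c\binom ck\epsilon^k\,\Phi_s^{(k)}\,,\qquad
B=\frac c2\Big[M\Phi_s^{(2)}-\Phi_e^{(2)}\Big]\,.
\label{expand}
\eeq

\subsection{Positive temperature}

In this subsection we measure energies in units of $T$, so that $y=x$. We normalize $\int g=1$ and put $\gamma=\rho_{M-1}*g$. Let $\nu_{h,w}$ give weight $1$ to the survey $(\delta_{h+w}+\delta_{h-w})/2$ and weight $-1/2$ to each of the point masses at $h\pm w\sqrt{1-x}$. We take
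\beq
\nu_w=w^{-2}\int dh\,\gamma(h)\,\nu_{h,w}\,.
\eeq
The functions $\varphi_{s,e}$ have bounded derivatives of every order. Taylor's formula then gives $\nu_w=\nu_0+O(w^2)$ in each argument, where $\nu_0$ is a differential operator.

To find it, let $\Psi(h_1)=x^{-1}\ln\int e^{x\varphi}\prod_{j\ge2}d\zeta_j$. At the point $h_1$, and before integration against $\gamma$, the operator $\nu_0$ gives
\beq
\frac x2\,(\Psi''+\Psi'^2)=\frac x2-\frac{x(1-x)}2\,{\rm Var}(m_1)\,.
\eeq
Here $m_1$ is the magnetization of spin 1, and the variance refers to the surveys $\zeta_j$ reweighted by $e^{x\varphi}$. Suppose that only $\zeta_2$ is not a point mass. On a tree $m_1$ is an affine function of $m_2$, with slope $\partial u/\partial h_1$, where $u$ is the message received by spin 2. Therefore ${\rm Var}(m_1)=(\partial u/\partial h_1)^2V_{\zeta_2}(u)$, where $V_\zeta(u)$ is the variance of $\tanh(h+u)$ under the weight $\cosh^x(h+u)\,d\zeta(h)$.

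By eq.~(\ref{eig}), integration against $\gamma$ gives the message $u$ the weight $g(u)$, times a factor $(1+\tau)/M$ for each bond crossed. There is one bond in the edge term and there are two in the site term. For every $\nu$ of zero mass we obtain the exact relation
\beq
B(\nu_0,\nu)=-\frac{c\,x(1-x)}{4M}\,\tau(1+\tau)\int du\,g(u)\int d\nu(\zeta)\,V_\zeta(u)\,.
\eeq
For $\nu=\nu_w$ the double integral is $W_0+O(w^2)$. Since $B(\nu_w-\nu_0,\nu_w-\nu_0)=O(w^4)$, it follows that
\beq
B(\nu_w,\nu_w)=-\frac{c\,x(1-x)}{4M}\,\tau W_0+O(\tau^2+\tau w^2+w^4)\,.
\label{quad}
\eeq

For the cubic term put $Z=e^{\varphi_s}$ and note that $x^{-1}\ln\int Z^x$ is the derivative of $(\int Z^x)^{n/x}$ at $n=0$. Apart from a factor $Z^n$, the Taylor coefficients of the latter are polynomials in $n$ and $x$. They can thus be computed for $n$ replicas divided into blocks of integer size $x$. There $\nu_0$ inserts
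\beq
\frac{nx}2+\frac12\sum_{a\ne b}q_{ab}\,s_i^as_i^b\,,\qquad q_{ab}=\one(a,b\ \text{in the same block})-(1-x)\,,\qquad q_{aa}=0\,.
\eeq
The rows of $q$ sum to $-(1-x)n$. Up to terms of order $n^2$ in the product of three insertions, we may therefore drop the constant and replace each spin by its centered value. Every replica index must then occur at least twice, which leaves
\beq
{\rm Tr}\,q^3\;\langle s_1s_2\rangle_c\langle s_2s_3\rangle_c\langle s_3s_1\rangle_c+\frac12\sum_{ab}q_{ab}^3\;\langle s_1s_2s_3\rangle_c^2\,.
\eeq
These are the correlations that define $\omega_1$ and $\omega_2$. As in Ref.~\cite{PRR}, they equal $(1-m_0^2)^3$ and $4m_0^2(1-m_0^2)^2$ respectively, each multiplied by $\prod_{i=1}^3(\partial_h\tilde u(J_i,h_i))^2$. At first order in $n$ we have ${\rm Tr}\,q^3=nx^2(1-x)$ and $\sum q_{ab}^3=nx(1-x)(1-2x)$. Using eq.~(\ref{eig}) on each of the three bonds,
\beq
\Phi_s^{(3)}=M^{-3}x(1-x)\,W(x)+O(\tau+w^2)\,,\qquad W(x)=xW_1+(1-2x)W_2\,.
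\label{cub}
\eeq

We now choose $w^2=\tau^{3/4}$ and $\epsilon$ of order $\tau$, and we truncate $\gamma$ to $|h|\le\ln^{2/3}(1/\tau)$. The truncation error is smaller than any power of $\tau$. Both $\gamma$ and $\rho_M$ are averages of bounded shifts of the field density, so their ratio at nearby points is at most $e^{C(1+|h|)}=\tau^{-o(1)}$. As $\epsilon/w^2=O(\tau^{1/4})$, the measure $\pi_0+\epsilon\nu_w$ is positive. Eqs.~(\ref{interp}), (\ref{expand}), (\ref{quad}) and (\ref{cub}) give
\beq
\beta\,(\liminf F_N-F_{RS})\ge x(1-x)\,\frac cM\left[\frac{\tau W_0}4\,\epsilon^2-\frac{M-1}{6M}\,W(x)\,\epsilon^3\right]-C\tau^{7/2}\,.
\eeq
If $W(x)>0$, the best choice is $\epsilon=M\tau W_0/[(M-1)W(x)]$, and the first term becomes
\beq
\frac{cM\,W_0^3\,\tau^3}{12(M-1)^2}\;\frac{x(1-x)}{W(x)^2}\,.
\eeq
Since $W(1/2)=W_1/2>0$, a bound of order $\tau^3$ always holds. If $W_2<W_1$, the maximum over $x$ is attained precisely at $x=W_2/W_1$, and it gives eq.~(\ref{resT}).

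\subsection{Zero temperature}

At $T=0$ the functions $\varphi_{s,e}$ have kinks and the surveys cannot be taken infinitesimal. Fix $\theta>0$ and put $y=\theta/w$. For a sum $X_j$ of $j$ independent random signs, let
\beq
\psi_j(t)=\theta^{-1}\ln\EE\,e^{\theta|t+X_j|}\,,\qquad b=\theta^{-1}\ln\cosh\theta\,.
\eeq
The function $\psi_j$ is even and convex, and it equals $|t|+jb$ for $|t|\ge j$. Hence $\psi_1''/2$ is the law of a symmetric variable $\xi\in[-1,1]$, and $\psi_1(t)=\EE|t+\xi|+b$.

Let $\nu_h$ give weight $1$ to the survey $(\delta_{h+w}+\delta_{h-w})/2$ and total weight $-1$ to the point masses at $h+w\xi$. We take
\beq
\nu=\int dh\,\gamma(h)\,\nu_h\,,\qquad\gamma(h)=g(h)\,\one(|h|\le1-w)\,.
\eeq
All these fields lie in $[-1,1]$, where $\rho_M\ge\kappa$. Thus $\pi_0+\epsilon\nu$ is positive for $\epsilon\le\kappa$.

The site term is $\varphi_s=|H_0+\sum_jJ_j[h_j]|+\sum_j\max(|h_j|,1)$. For fields in $[-1,1]$ the edge term is $\varphi_e=1+|h_1+Jh_2|$. The signs $J$ can be dropped because $\nu$ is even. For $k\ge2$ we get
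\beq
\Phi_s^{(k)}=w^2\int dt\,d_k(t)\,(\gamma^{*k}*\rho_{c-k})(wt)\,,\qquad
\Phi_e^{(2)}=w^2\int dt\,d_2(t)\,(\gamma*\gamma)(wt)\,,
\eeq
where
\beq
d_k(t)=\sum_{j=0}^k(-1)^{k-j}\binom kj\,\EE\,\psi_j(t+\xi_1+\dots+\xi_{k-j})\,.
\eeq
The function $d_k$ depends only on $k$ and $\theta$, and it vanishes for $|t|\ge k$. We put $I_k=\int d_k$.

We need the sign of $I_2$. Let $a_j=\int(\psi_j-|t|-jb)\,dt$. The identity $\int(\EE|t+X|-|t|)\,dt=\EE X^2$, valid for bounded centered $X$, gives $I_2=a_2-2a_1$. If $X'$ is an independent copy of $X$, direct integration also gives
\beq
\int dt\,\big({\rm Var}|t+X|-{\rm Var}X\big)=-\tfrac13\,\EE|X-X'|^3\,.
\eeq
Therefore $a_j=j-\frac\theta6\,\EE|X_j-X_j'|^3+O(\theta^2)$. This third moment is $4$ for $j=1$ and $12$ for $j=2$, so $I_2=-\frac23\theta+O(\theta^2)$. We fix an absolute value of $\theta$ for which $I_2<0$.

The difference $g-\gamma$ is supported on two intervals of length $w$. Eq.~(\ref{eig0}) then implies
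\beq
M(\gamma*\gamma*\rho_{M-1})(0)-\int\gamma^2=\tau-2g(1)^2w+O(w^2+\tau w)\,.
\eeq
The even function $\gamma*\gamma*\rho_{M-1}$ is smooth. On the other hand, the two jumps of $\gamma$ give $(\gamma*\gamma)(wt)=\int\gamma^2-g(1)^2w|t|+O(w^2)$ for $|t|\le2$. With $I'=\int(|t|-2)\,d_2(t)\,dt$ we find
\beq
B(\nu,\nu)=\frac c2\,w^2\big[I_2\tau+I'g(1)^2w+O(w^2+\tau w)\big]\,,\qquad
\Phi_s^{(3)}=w^2\big[I_3\Omega+O(w)\big]\,,
\eeq
while $\Phi_s^{(k)}=O(w^2)$ for larger $k$. The choice $w=\alpha\tau/g(1)^2$, $\epsilon=\alpha\tau/[M(M-1)\Omega]$ in eq.~(\ref{expand}) yields
\beq
\Phi(\pi_0+\epsilon\nu)-\Phi(\pi_0)=c\,\epsilon^2w^2\tau\left[\frac{I_2}2+\frac{\alpha I'}2+\frac{\alpha I_3}6+O(\tau)\right].
\eeq
For a small absolute constant $\alpha$ and small $\tau$, the bracket is below $I_2/4$. This proves the first inequality of (\ref{res0}).

\section{Two solutions of the cavity equations}
\label{two}

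\subsection{An exact identity}

From now on $T=0$ and we work on the infinite tree of connectivity $c$. Given a finite subtree, draw the cavity fields entering it independently from $\rho_M$. Compute the others from
\beq
h_{j\to i}=H_j+\sum_{k\in\partial j\setminus i}u_{k\to j}\,,\qquad u_{j\to i}=J_{ij}[h_{j\to i}]\,.
\eeq
By eq.~(\ref{RS}) these prescriptions are consistent. They define a random solution on the whole tree, whose law is invariant under automorphisms.

Let $h_i=H_i+\sum_ju_{j\to i}$ and $s_i=\sign h_i$. On every finite subtree, $s$ minimizes the energy with the entering messages as boundary fields. For an invariant configuration we define the energy per site at a root $o$ by
\beq
e(s)=-\EE\Big[H_os_o+\frac12\sum_{j\in\partial o}J_{oj}s_os_j\Big]\,.
\eeq
The maxima $\varphi_s$ and $\varphi_e$ are attained at $s$, and the terms containing cavity fields cancel in $\Phi(\pi_0)$. Hence $e(s)=E_{RS}$.

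The messages need not be functions of the disorder. To measure their residual randomness we use the two-copy construction \cite{PPR,AB}. A prime denotes a second solution, independent of the first given the disorder, and a bar denotes the conditional mean given the disorder. Quantities that belong to disjoint branches directed toward the root are independent. In particular, $\bar u_{j\to i}$ depends only on the disorder of its own branch. When computing probabilities we use the gauge in which all $J_{ij}=1$. In this gauge the fields are still independent, with the same even density.

Consider one step of the recursion, $h=H_0+\sum_{i=1}^Mu_i$ and $u=[h]$, in both copies. We set
\beq
\delta_i=u_i-u_i'\,,\qquad D=\sum_i\delta_i\,,\qquad\delta=u-u'\,,\qquad\mu_k=\EE|\delta|^k\,.
\eeq
The variables $\delta$ and $\delta_i$ have the same symmetric law. The useful object is the primitive of the eigenvector,
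\beq
\Gamma(h)=\int_0^{[h]}g(t)\,dt\,,\qquad G=\Gamma(h)-\Gamma(h')\,.
\eeq
Note that $G$, $\delta$ and $D$ never have opposite signs, and that $\kappa|\delta|\le|G|\le C|\delta|\le C|D|$. Integrating eq.~(\ref{eig0}) from $0$ to $u_i$ gives
\beq
\EE\big[\Gamma(h)\,\big|\,u_i,u_i'\big]=\frac{1+\tau}M\,\Gamma(u_i)\,,
\label{Gam}
\eeq
and likewise for $h'$. It follows that $\EE[G\sum_i\chi(\delta_i)]=(1+\tau)\,\EE[G\chi(\delta)]$ for any continuous $\chi$. Equivalently,
\beq
\tau\,\EE[G\chi(\delta)]=\EE\big[G\,(\chi(D)-\chi(\delta))\big]+\EE\Big[G\Big(\sum_i\chi(\delta_i)-\chi(D)\Big)\Big]\,.
\label{master}
\eeq

Let $\chi$ be odd, increasing, and convex on the positive axis. The first term on the right measures the loss due to clipping, and its integrand is non-negative. Take $D>0$, the other sign being symmetric. We keep only the values of $H_0$ for which $h'=1-r$ with $0<r<D/(2M)\le1$. For these values $\delta=r$, $G\ge\kappa r$ and $\chi(\delta)\le\chi(D)/2$, and the density of $H_0$ is at least $\kappa$. Integrating over $r$,
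\beq
\EE\big[G\,(\chi(D)-\chi(\delta))\big]\ge\kappa\,\EE\big[D^2\chi(|D|)\big]\ge\kappa\,\EE\big[\delta^2\chi(|\delta|)\big]\,.
\label{loss}
\eeq

\subsection{Size of the difference}

For $\chi(t)=t$ the last term of eq.~(\ref{master}) vanishes, and so $\kappa\mu_3\le\tau\,\EE[G\delta]$. If $\tau\le0$, then $\delta=0$ and $s$ is a function of the disorder. If $\tau>0$, as we assume in what follows, then $\mu_3\le C\tau\mu_2$. Together with $\mu_2^2\le\mu_1\mu_3$ this gives
\beq
\mu_2\le C_0\,\tau\mu_1
\label{m2}
\eeq
for a constant $C_0$.

To bound $\mu_1$, replace the inputs $u_k'$ by $u_k$ one at a time. This writes $G=\sum_kG_k$, where $G_k$ has the sign of $\delta_k$. At each step the other inputs are independent with law $P$, so eq.~(\ref{Gam}) gives $\EE|G_k|=(1+\tau)\,\EE|G|/M$. Hence
\beq
\tau\,\EE|G|=\EE\Big[\sum_k|G_k|-|G|\Big]\ge\EE\big[|G_1|+|G_2|-|G_1+G_2|\big]\,.
\eeq
When $\delta_1\delta_2<0$, the second replacement retraces an interval of length $\min(|\delta_1|,|\delta_2|)$. The last bracket is then twice the integral of $g$ over the part of this interval in $[-1,1]$. Its average over $H_0$ is at least $\kappa$ times the length. The signs of $\delta_1$ and $\delta_2$ are independent and symmetric, and therefore
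\beq
\int_0^\infty\PP(|\delta|>t)^2\,dt=\EE\min(|\delta_1|,|\delta_2|)\le C\tau\mu_1\,.
\eeq
Split $\mu_1=\int_0^\infty\PP(|\delta|>t)\,dt$ at $t_0=2C_0\tau$. The part above $t_0$ is at most $\mu_2/t_0\le\mu_1/2$, by eq.~(\ref{m2}). The part below is at most $(Ct_0\tau\mu_1)^{1/2}$, by the Cauchy-Schwarz inequality. We conclude that
\beq
\mu_1\le C\tau^2\,,\qquad\mu_2\le C\tau^3\,.
\label{mom}
\eeq

Finally we control the tails. Let $Y(z)=\EE(e^{z|\delta|}-1)$ and $b_i=e^{z|\delta_i|}-1$, and take $\chi(t)=\sinh zt$. Comparing power series,
\beq
\Big|\chi(D)-\sum_i\chi(\delta_i)\Big|\le\prod_i(1+b_i)-1-\sum_ib_i\,.
\eeq
Every term on the right contains at least two factors $b_i$. Since $|G|\le C\sum|\delta_i|$, the last term of eq.~(\ref{master}) is at most $CYY'$ in modulus as long as $Y\le1$. Here primes denote derivatives in $z$. The left side of eq.~(\ref{master}) is at most $C\tau Y'$, and the right side of eq.~(\ref{loss}) is at least $\kappa(Y''-\mu_2)$. Thus
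\beq
Y''\le\mu_2+C(\tau+Y)\,Y'\,,\qquad Y(0)=0\,,\qquad Y'(0)=\mu_1\,.
\eeq
While $Y\le\tau$ and $z\le1/\tau$, Gronwall's inequality and eq.~(\ref{mom}) give $Y'\le C\tau^2$. Hence $Y$ remains below $\tau$ up to $z=\kappa/\tau$. By Jensen's inequality, for $\tau\le1$,
\beq
\EE\,e^{\kappa|u-\bar u|/\tau}\le\EE\,e^{\kappa|\delta|/\tau}\le2\,.
\label{tail}
\eeq

\section{The upper bound}
\label{upper}

We will construct a configuration $\hat s$ on the tree that is a function of the disorder and of independent random labels on the sites, and that commutes with automorphisms. Such a function can be approximated by rules of finite range. These rules can be applied on the random graph, where almost all neighborhoods are trees \cite{Lyons}. Therefore
\beq
\limsup_{N\to\infty}E_N\le e(\hat s)\,.
\label{factor}
\eeq
For $\tau\le0$ we can take $\hat s=s$, and eq.~(\ref{interp}) with $\pi=\pi_0$ gives $E_N\to E_{RS}$. For $\tau>0$ we imitate $s$ everywhere except for the correlations between a sparse set of sites. We use freely the mass-transport principle \cite{BLPS}, by which an invariant redistribution of a quantity among the sites preserves its mean.

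\subsection{Soft spins and branching points}

Let $w=C\tau\ln(1/\tau)$, and let $Z$ be an independent random set that contains each site with probability $w^{12}$. A site is {\it bad} if it belongs to $Z$, or if one of its incoming messages, in either copy, differs from its conditional mean by more than $w/c$. The other sites are {\it good}. By eq.~(\ref{tail}) the constant in $w$ can be chosen so that
\beq
\PP({\rm bad})\le Cw^{12}\,.
\label{bad}
\eeq
At a good site, the total field and all outgoing cavity fields are within $w$ of their conditional means.

A site is {\it soft} if $|\bar h_i|\le w$. At a good site that is not soft, $s_i=s_i'=\sign\bar h_i$. Let $K$ be the set of soft sites from which at least three disjoint infinite soft paths start. These {\it branching points} are the trifurcations of percolation theory \cite{BK}. Both the soft sites and $K$ are determined by the disorder.

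We call a directed edge {\it marked} if $|\bar h_{j\to i}|\le1+w$. It is {\it persistent} if it is the last edge of an infinite non-backtracking chain of marked edges. All edges leaving a soft site are marked, so a site of $K$ receives at least three persistent edges.

Let $I$ be the indicator of persistence and let $Q=\EE[g(u)I]$. In one step of the recursion,
\beq
I\le\one(|\bar h|\le1+w)\Big(\sum_{k=1}^MI_k-I_1I_2\Big)\,.
\eeq
A marked edge has $|h|\le1+w+|h-\bar h|$, and $h-\bar h=\sum_k(u_k-\bar u_k)$ is independent of $H_0$. We condition on branch $k$ and use eq.~(\ref{eig0}) for the region $|h|\le1$. For the remaining region we use the bounded density of $H_0$ and $\EE|u-\bar u|\le\mu_1\le w$. This gives
\beq
\EE\big[g(u)\,\one(|\bar h|\le1+w)\,\big|\,\text{branch }k\big]\le\frac{1+\tau}M\,g(u_k)+C\big(w+|u_k-\bar u_k|\big)\,.
\eeq
By eq.~(\ref{bad}), $\EE[I_k|u_k-\bar u_k|]\le CwQ+Cw^{12}$. The term $I_1I_2$ contributes at least $\kappa Q^2$, because the edge is marked with probability at least $\kappa$ whatever its inputs are. Since $\tau\le w$, we arrive at
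\beq
Q\le(1+Cw)\,Q+Cw^{12}-\kappa Q^2\,,
\eeq
and hence $Q\le Cw$. Given all its incoming branches, a site is soft with probability at most $Cw$. Therefore
\beq
\PP({\rm persistent})\le Cw\,,\qquad\PP(o\in K)\le Cw^4\,.
\label{dens}
\eeq

\subsection{Construction of the configuration}

We call {\it free} the soft sites outside $K\cup Z$, and {\it pinned} the sites that are neither free nor in $K$.

A connected component of free sites is adjacent to at most two sites of $K$. Indeed, each adjacent site of $K$ provides an infinite soft path leading away from the component. Three of them would produce a branching point inside it. For the same reason, a component of the soft sites outside $K$ has at most two infinite directions. Each of these is cut by $Z$ with probability one, so all free components are finite.

The configuration $\hat s$ is defined in three steps:
\begin{enumerate}
\item Each pinned spin is set to $\sign\bar h_i$.
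\item The spins of $K$ are drawn independently given the disorder, with means $\bar s_i$.
\item The energy is minimized exactly in each free component. The minimizer is almost surely unique.
\end{enumerate}
For comparison, let $\tilde s$ be defined in the same way, but with the values $s_i$ on $K$ in the second step. To obtain $\tilde s$ from $s$, we first impose the pins and then minimize. The pins change only bad sites, and the minimization lowers the energy. By the Cauchy-Schwarz inequality,
\beq
e(\tilde s)\le E_{RS}+\EE\big[(2c+2|H_o|)\,\one(o\ {\rm bad})\big]\le E_{RS}+Cw^6\,.
\label{etilde}
\eeq

After the minimization, the energy is a sum of terms that involve at most two spins of $K$. Terms involving at most one have the same conditional mean in $\hat s$ and $\tilde s$. The others are associated with {\it links}: pairs $a,b\in K$ that are neighbors or are adjacent to the same free component $U$. For neighbors we put $U=\emptyset$.

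Let ${\cal E}(s_a,s_b)$ be the minimum energy of the link, including the fields in $U$ and all bonds touching $U$, or the single bond if $U$ is empty. Independent values at $a$ and $b$ can be obtained by taking one from each copy. Hence
\beq
e(\hat s)-e(\tilde s)=\frac14\,\EE\sum_{b\ \text{linked to}\ o}X_{ob}\,,\qquad
X_{ab}={\cal E}(s_a,s_b')+{\cal E}(s_a',s_b)-{\cal E}(s_a,s_b)-{\cal E}(s_a',s_b')\,.
\label{swap}
\eeq
Each end of a link is attached through one bond, so $|X|\le4$.

We call a link good if its ends, the sites of $U$ and the neighbors of $U$ are all good. A bad site affects at most $c$ links. The links that are not good therefore contribute at most $Cw^{12}$ to eq.~(\ref{swap}).

\subsection{The cost of a link}

Consider a good link, in the gauge $J=1$. Let $a=v_0,v_1,\dots,v_L=b$ be its path. We call bond $k$ the bond between $v_{k-1}$ and $v_k$, and we put $\eta_k=h_{v_k\to v_{k-1}}$. The sites of the path are soft and good, so
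\beq
|\eta_k|\le1+2w\,,\qquad|\eta_k-\eta_k'|\le2w\,.
\label{eta}
\eeq
We claim that for all $1\le k,l\le L$,
\beq
X\le2(1+\eta_k)+2(1-\eta_l)+Cw\,.
\label{link}
\eeq

Both copies agree with the pins around $U$. Their energies on the link are thus ${\cal E}(s_a,s_b)$ and ${\cal E}(s_a',s_b')$. We bound the other two terms of $X$ by trial configurations. The first equals $s$ on the $a$ side of bond $k$ and $s'$ on its $b$ side. The second equals $s'$ on the $a$ side of bond $l$ and $s$ on its $b$ side.

Taking $k=l$ gives
\beq
X\le(s_{v_{k-1}}-s'_{v_{k-1}})(s_{v_k}-s'_{v_k})\qquad\text{for every }k\,.
\eeq
This proves (\ref{link}) for $k=l$. It also shows that $X\le0$ unless $s-s'$ is a non-zero constant along the path. If $X\le0$, the claim follows from eq.~(\ref{eta}). By the symmetry between the copies and eq.~(\ref{eta}), it remains to treat the case $s=+1$, $s'=-1$ along the whole path.

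Let ${\cal B}$ be the part of $U$ between bonds $k$ and $l$. Let ${\cal D}$ be the energy of $s'$ minus that of $s$ on ${\cal B}$, including the bonds to pinned sites but not bonds $k$ and $l$. Each trial configuration breaks one bond.

If $k<l$, both trial configurations equal $s'$ on ${\cal B}$, and so $X\le4+{\cal D}$. Remove bond $k$ and consider the branch of $v_k$ in the primed copy. By the definition of the cavity field, turning $v_k$ from $-1$ to $+1$ has minimum cost $-2\eta_k'$. One way of doing so is to replace $s'$ by $s$ on ${\cal B}$, while the branch of $v_l$ acts through its message $[\eta_l']$. This costs $-{\cal D}-2[\eta_l']$. Hence ${\cal D}\le2\eta_k'-2[\eta_l']$, and
\beq
X\le4+2\eta_k'-2[\eta_l']\,.
\eeq

If $l<k$, both trial configurations equal $s$ on ${\cal B}$, and so $X\le4-{\cal D}$. The same argument in the unprimed copy, applied to the branch of $v_l$, gives $2\eta_l\le{\cal D}+2[\eta_k]$. Hence
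\beq
X\le4+2[\eta_k]-2\eta_l\,.
\eeq
In both cases eq.~(\ref{link}) follows from eq.~(\ref{eta}).

\subsection{Counting the links}

Let $t_\pm=\min_k(1\mp\eta_k)$ and $t^*=\max(t_+,t_-)$. Eq.~(\ref{link}) and $X\le4$ give
\beq
X\le Cw+4\min(t^*,1)\,.
\label{Xt}
\eeq
We now bound the mean number ${\cal N}(t)$ of good links at $o$ with $t^*>t$, for $t\le1$. By symmetry it is enough to consider $t_+>t$. In that case all the $\eta_k$ lie in $[-1-2w,1-t]$.

By eq.~(\ref{eig0}), for one step of the recursion along the path,
\beq
\EE\big[g(u)\,\one(-1-2w\le h\le1-t)\,\big|\,u_1\big]\le\frac{1+\tau}M\,g(u_1)+Cw-\kappa t\le\frac{1-\kappa t}M\,g(u_1)\,,
\eeq
provided that $t\ge C_1w$, with $C_1$ a sufficiently large constant.

The far end $b$ receives two persistent edges from outside the path. By eq.~(\ref{dens}) this has probability at most $Cw^2$. We start from this event and apply the previous inequality $L-1$ times toward $o$.

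The root also receives two persistent edges from outside the path. They belong to independent branches and give another factor $Cw^2$. Finally the root is soft, which gives a factor $Cw$ on averaging over $H_o$. There are $cM^{L-1}$ paths of length $L$, and so
\beq
{\cal N}(t)\le Cw^5\sum_{L\ge1}(1-\kappa t)^{L-1}\le\frac{Cw^5}t\,,\qquad C_1w\le t\le1\,.
\eeq

By eq.~(\ref{dens}), the mean number of all links at $o$ is at most $Cw^4$. Inserting eq.~(\ref{Xt}) into eq.~(\ref{swap}), and using eq.~(\ref{etilde}), we obtain
\beq
e(\hat s)-E_{RS}\le Cw^6+Cw\cdot w^4+C\int_{C_1w}^1{\cal N}(t)\,dt\le Cw^5\ln\frac1w\,.
\eeq
With $w=C\tau\ln(1/\tau)$ and eq.~(\ref{factor}), this is the last inequality of (\ref{res0}), and the proof is complete.

\section{Conclusions}
\label{concl}

We have shown that the critical eigenvector controls the true thermodynamics of the spin glass in a field on a random regular graph. At positive temperature the six-point integrals of Ref.~\cite{PRR} give a rigorous cubic lower bound on the excess free energy. When $\lambda<1$, this bound is optimized at $x=\lambda$. At zero temperature the excess energy is $\tau^5$ up to logarithms, for every connectivity, and a local algorithm achieves this accuracy. The amplitude of the lower bound now involves the boundary value $g(1)$ as well as the triple integral $\Omega$. The key to the upper bound is the exact identity (\ref{master}), which shows that the disorder determines the cavity fields to within a distance of order $\tau$.

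Several points remain open. We expect that the factor $\ln^6(1/\tau)$ can be removed. At $T>0$ we have proved only a lower bound, and comparison of the two results suggests a crossover at $T\sim\tau$. We have measured the distance from criticality by the eigenvalue. It is expected to be linear in $H_c-H$ at a generic crossing, but we have neither proved nor used this. Finally, the constants are not uniform as $\Delta\to0$. The case of $\pm1$ couplings in a strictly uniform field, where the local fields have atoms, is not covered.

\appendix

\section{Existence of the zero-temperature critical point}

We check that the range of $\tau$ in (\ref{res0}) is attained for every $M\ge2$. By eq.~(\ref{eig0}), $1+\tau\le2M\sup_{|t|\le2}\rho_{M-1}(t)$. Thus $\tau<0$ for every solution $P$ when $|H|$ or $\Delta$ is large enough.

For weak fields, eq.~(\ref{Gam}) gives $\EE[h\Gamma(h)]=\EE[H_0\Gamma(h)]+(1+\tau)\,\EE[u\Gamma(u)]$. On the other hand, $h\Gamma(h)=u\Gamma(u)+\Gamma(1)(|h|-1)_+$. Therefore
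\beq
\tau\,\EE[u\Gamma(u)]\ge\Gamma(1)\big[\EE(|h|-1)_+-\EE|H_0|\big]\,.
\eeq
Suppose that $\tau\le0$ along a sequence of solutions with $H,\Delta\to0$. Then $\EE(|h|-1)_+\to0$, and every limit of $P$ solves $u\stackrel d=u_1+\dots+u_M$. Comparing variances, the limit is the point mass at zero. A constant test function in the symmetric eigenvalue problem (\ref{eig0}) then gives $1+\tau\to M$, which is a contradiction. Hence $\tau>0$ for every solution when the field is weak enough.

Now take any continuous path from weak to strong fields with $\Delta>0$. The right side of eq.~(\ref{RS}) defines a continuous compact map of the convex set of densities of $h$. By the Leray-Schauder continuation principle \cite{LS}, a connected set of solutions joins the two ends of the path. The eigenvalue is continuous on this set, so $\tau$ takes every value in a neighborhood of zero.

\end{document}
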